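\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\para}{\par\medskip\refstepcounter{theorem}\noindent\thetheorem.\quad}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}

\title{Embeddings of derived categories and minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
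We study fully faithful functors between the derived categories of two smooth
projective varieties of the same dimension. When the canonical class of the
source is pseudo-effective, we prove that the orthogonal to the image is
supported on a proper closed subset. Pluricanonical forms pass from the source
to the target and vanish on this subset. It follows that the derived category
of a variety with semiample canonical class is minimal in its birational class.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Orlov \cite{O1}, a fully faithful exact functor
$\Phi:D^b(X)\to D^b(Y)$ between the derived categories of smooth projective
varieties is given by a kernel on $X\times Y$. If $\Phi$ is an equivalence, it
commutes with the Serre functors, and this ties the two canonical classes
together. The canonical rings are then isomorphic \cite{O2}, the kernel is
compatible with the pluricanonical maps \cite{To}, \cite{LO}, and varieties of
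general type are $K$-equivalent \cite{K1}. An embedding need not commute with
the Serre functors, and these arguments do not apply to it.

Embeddings with $\dim X=\dim Y$ are the ones that occur in birational geometry.
Blow-ups and standard flips give examples \cite{BO1}. This led Bondal and Orlov
to propose that the minimal model program minimizes the derived category within
a birational class \cite{BO2}; see also \cite{K2}. In these examples the
orthogonal to $D^b(X)$ is supported on the exceptional locus. We ask whether an
arbitrary embedding behaves in the same way.

The closest earlier result is due to Kawatani and Okawa \cite{KO}. They show
that in a two-term semiorthogonal decomposition of $D^b(Y)$ one of the components
is supported on the base locus of $|K_Y|$. This was refined in \cite{Li} and
\cite{Pi}. Their theorem says nothing when $|K_Y|$ is empty, and it becomes false
if $|K_Y|$ is replaced by $|mK_Y|$, as the structure sheaf of an Enriques surface
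shows. Minimal models can even have components with trivial Grothendieck group
and Hochschild homology \cite{BBKS}, \cite{GO}. So a comparison of cohomology
does not by itself show that an embedding is an equivalence.

We prove that the situation changes when one component is the derived category
of a variety of the same dimension. The main result is Theorem \ref{main}.
\emph{If $\dim X=\dim Y$ and $K_X$ is pseudo-effective, then the image of any
fully faithful functor $D^b(X)\to D^b(Y)$ contains the structure sheaves of all
points of a dense open subset of $Y$.} Over $\mathbb C$ the hypothesis means that
$X$ is not uniruled \cite{BDPP}, and it cannot be dropped. There is no restriction
on the dimension, the characteristic or the kernel.

In \S 3 we locate the support of the orthogonal. The canonical ring of $X$ embeds
in that of $Y$, and all forms of positive degree in the image vanish on this
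support (Theorem \ref{ring}). We deduce one half of the picture of Bondal and
Orlov (Theorem \ref{minimal}). \emph{If $K_Y$ is semiample and $X$ is birational
to $Y$, then every fully faithful functor $D^b(X)\to D^b(Y)$ is an equivalence.}

The proof replaces commutation with the Serre functors by a canonical
endomorphism of the kernel, twisted by $K_Y-K_X$. A trace computation shows that
it has nonzero eigenvalues. Pseudo-effectivity of $K_X$ prevents these eigenvalues
from reaching zero along $X\times\{y\}$, and this splits an object of $D^b(X)$ off
the sheaf $\cO_y$.

These results fall short of the whole picture in two respects. We construct no
embeddings, so we do not prove the conjecture of \cite{BO1} that flops are derived
equivalences. (The existence statement for general $K$-inequalities is false
\cite{ZZ}.) And when $X$ and $Y$ are not birational, we have not been able to prove
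that the embedding of canonical rings is surjective.

\section{Preliminaries}

\para\label{setup}
We work over an uncountable algebraically closed field $k$ of any characteristic.
Varieties are irreducible and points are closed. All functors are $k$-linear, and
pull-backs, push-forwards, tensor products and duals are derived.

Let $X$ and $Y$ be smooth projective varieties of the same dimension $n$, and let
$p$, $q$ be the projections of $X\times Y$ onto $X$ and $Y$. Let
$\Phi:D^b(X)\to D^b(Y)$ be a fully faithful exact functor. It has adjoints
\cite{BV}. By \cite[Theorem 2.2]{O1} we have $\Phi\cong q_*(E\ot p^*(-))$ for an
object $E\in D^b(X\times Y)$, unique up to isomorphism. The right and left
adjoints are
\begin{equation}\label{adj}
\begin{aligned}
\Phi^!(F)&=p_*(E^\vee\ot p^*\omega_X\ot q^*F)[n],\\
\Phi^*(F)&=p_*(E^\vee\ot q^*\omega_Y\ot q^*F)[n].
\end{aligned}
\end{equation}
We write $E_x$ and $E_y$ for the restrictions of $E$ to $\{x\}\times Y$ and
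$X\times\{y\}$. Thus $E_x=\Phi(\cO_x)$.

Denote by $\cA$ the essential image of $\Phi$, and put $\cB=\cA^\perp=\ker\Phi^!$.
Then $\cA={}^\perp\cB$ and ${}^\perp\cA=\cB\ot\omega_Y^{-1}$. Put
$$
W=\{\,y\in Y\mid \cO_y\notin\cA\,\}.
$$

\begin{lemma}\label{closed}
The set $W$ is closed, and it is the union of the supports of the objects of
$\cB$. In particular, $\Phi$ is an equivalence if and only if $W$ is empty.
\end{lemma}

\begin{proof}
The category $D^b(Y)$ has a split generator \cite{BV}. Its projection $B$ to $\cB$
split generates $\cB$, so every object of $\cB$ is supported on $\supp B$. Moreover
$\cO_y\in\cA$ if and only if $\Ext^\bullet(\cO_y,B)=0$, which means that
$y\notin\supp B$. Hence $W=\supp B$.
\end{proof}

\para\label{spectral}
We need a version for complexes of the spectral construction for Higgs bundles
\cite{BNR}. Let $L$ be a line bundle on a smooth variety $Z$. Let $\pi:T\to Z$ be
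its total space and $\tau$ the tautological section of $\pi^*L$. Given
$M\in D^b(Z)$ and a morphism $\varphi:M\to M\ot L$, let $\widetilde M\in D^b(T)$ be
a cone of
$$
\tau-\varphi:\ \pi^*(M\ot L^{-1})\longrightarrow\pi^*M .
$$
We call the closed set $S(M,\varphi)=\supp\widetilde M$ the \emph{spectrum} of
$\varphi$. A point $(z,\lambda)$, where $\lambda$ lies in the fibre of $L$ at $z$,
belongs to the spectrum if and only if $\lambda$ is an eigenvalue of $\varphi$ on
the cohomology of the derived fibre of $M$ at $z$. Hence the spectrum maps onto
$\supp M$, and its formation commutes with restriction to smooth subvarieties.

\begin{lemma}\label{split}
\textup{(a)} There is an isomorphism $M\cong\pi_*\widetilde M$ which identifies
$\varphi$ with multiplication by $\tau$. The spectrum is finite over $Z$.

\textup{(b)} Suppose that a connected component of the spectrum does not meet the
zero section. Then $(M,\varphi)\cong(M_1,\varphi_1)\oplus(M_2,\varphi_2)$, where
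$M_1\ne0$ and $\varphi_1$ is an isomorphism. If $M_2=0$, this component is the
whole spectrum.
\end{lemma}

\begin{proof}
We have $\pi_*\pi^*M=\bigoplus_{i\ge0}M\ot L^{-i}$, and $\pi_*(\tau-\varphi)$ is the
morphism
$$
1-\varphi:\ \bigoplus_{i\ge1}M\ot L^{-i}\longrightarrow\bigoplus_{i\ge0}M\ot L^{-i}.
$$
Together with the inclusion of the summand $M$, it defines an endomorphism of
$\bigoplus_{i\ge0}M\ot L^{-i}$ which is triangular with identities on the diagonal.
This endomorphism is invertible, as one sees on cohomology sheaves. Therefore the
composition $M\to\pi_*\pi^*M\to\pi_*\widetilde M$ is an isomorphism. It takes
$\varphi$ to $\tau$, because the composition of $\tau-\varphi$ with
$\pi^*M\to\widetilde M$ is zero. Since $\pi$ is affine, the cohomology sheaves of
$\widetilde M$ have coherent direct images, so their supports are finite over $Z$.
This proves (a).

For (b), write $\widetilde M=\widetilde M_1\oplus\widetilde M_2$, where
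$\widetilde M_1$ is supported on the given component and $\widetilde M_2$ on the
others. Put $M_i=\pi_*\widetilde M_i$. The section $\tau$ is invertible near the
support of $\widetilde M_1$, and $\pi_*$ kills no nonzero object.
\end{proof}

For $F\in D^b(Y)$ there is a trace map
$\tr:\Ext^n(F,F\ot\omega_Y)\to H^n(Y,\omega_Y)=k$. By Serre duality the pairing
\begin{equation}\label{serre}
\Hom(F,F\ot\omega_Y)\times\Ext^n(F,F)\longrightarrow k,\qquad
(\alpha,\beta)\longmapsto\tr(\alpha\circ\beta)
\end{equation}
is perfect. The next lemma is about a family of twisted endomorphisms with zero
eigenvalues. It is essential that the eigenvalues vanish over an open set, and not
only on one fibre.

\begin{lemma}\label{trace}
Let $V\subset X$ be an affine open subset and $x\in V$. Let $M\in D^b(V\times Y)$,
and let $\varphi:M\to M\ot q^*\omega_Y$ be a morphism whose spectrum lies in the
zero section. Put $M_x=q_*(M\ot p^*\cO_x)$. Then for every
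$\varepsilon\in\Ext^n(\cO_x,\cO_x)$ the morphism
$$
q_*(\varphi\ot p^*\varepsilon):\ M_x\longrightarrow M_x\ot\omega_Y[n]
$$
has trace zero.
\end{lemma}

\begin{proof}
By Lemma \ref{split}(a) we may assume that $M=\pi_*C$ and $\varphi=\tau$, where $C$
is a bounded complex of coherent sheaves on $T$ whose cohomology is killed by some
power $\tau^m$. For $0\le j\le m$, let $Z^{i,j}\subset C^i$ be the sheaf of cocycles
whose cohomology class is killed by $\tau^j$. Thus $Z^{i,0}$ consists of the
coboundaries and $Z^{i,m}$ of all cocycles. The subcomplexes
$$
\cdots\longrightarrow C^{i-2}\longrightarrow C^{i-1}\longrightarrow Z^{i,j}
\longrightarrow0,
$$
ordered lexicographically by $(i,j)$, form a finite filtration of $C$. Each graded
piece is either acyclic, or a single coherent sheaf killed by $\tau$.

Choose a finite resolution $P$ of $\cO_x$ by vector bundles on $V$. As $V$ is
affine, $\varepsilon$ is represented by a morphism of complexes $P\to P[n]$. The
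morphisms $\pi$ and $q:V\times Y\to Y$ are affine, so the operation
$$
C\longmapsto q_*(\pi_*C\ot p^*P)
$$
can be performed term by term and is exact. It represents $M_x$ by a filtered
bounded complex of quasi-coherent sheaves whose graded pieces have coherent
cohomology. The morphism in question is represented by the chain map
$\tau\ot\varepsilon$. This chain map preserves the filtration, and it is zero on
every graded piece that is not acyclic. Its trace vanishes by Lemma A of the
Appendix.
\end{proof}

\para\label{nonnef}
Suppose that $K_X$ is pseudo-effective. Fix an ample divisor $H$ on $X$, and write
$\mathbf B(D)$ for the stable base locus of a $\mathbb Q$-divisor $D$. The
\emph{non-nef locus} of $K_X$ is
$$
N=\bigcup_{\delta\in\mathbb Q,\ \delta>0}\mathbf B(K_X+\delta H).
$$
The divisors $K_X+\delta H$ are big, so $N$ is a countable union of proper closed
subsets. Every pluricanonical form of positive degree vanishes on $N$.

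We use the following theorem, proved in \cite[Proposition 2.8]{ELMNP} in
characteristic zero and in \cite{Mu} in positive characteristic. \emph{Let $D$ be a
big $\mathbb Q$-divisor on a smooth projective variety, and let
$x\in\mathbf B(D+H')$ for some ample $\mathbb Q$-divisor $H'$. Then there is $c>0$
such that $\mult_xD'\ge c$ for every effective $D'\sim_{\mathbb Q}D$.}

\begin{lemma}\label{curve}
Let $\Gamma\subset X$ be an irreducible curve not contained in $N$. Then
$K_X\cdot\Gamma\ge0$, and the inequality is strict if $\Gamma$ meets $N$.
\end{lemma}

\begin{proof}
For every rational $\delta>0$ there is an effective
$D_\delta\sim_{\mathbb Q}K_X+\delta H$ whose support does not contain $\Gamma$.
Letting $\delta$ tend to zero in $D_\delta\cdot\Gamma\ge0$, we get the first
assertion.

Let $x\in\Gamma\cap N$, and choose $\delta_0>0$ with
$x\in\mathbf B(K_X+2\delta_0H)$. Let $c$ be the constant given by the theorem above
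for $D=K_X+\delta_0H$. If $\delta<\delta_0$, we can add to $D_\delta$ an effective
divisor which is $\mathbb Q$-linearly equivalent to $(\delta_0-\delta)H$ and misses
$x$. Hence $D_\delta\cdot\Gamma\ge\mult_xD_\delta\ge c$, and in the limit
$K_X\cdot\Gamma\ge c$.
\end{proof}

\section{Embeddings of derived categories}

We keep the notation of \ref{setup}.

\begin{theorem}\label{main}
Let $X$ and $Y$ be smooth projective varieties of the same dimension, and suppose
that $K_X$ is pseudo-effective. Let $\Phi:D^b(X)\to D^b(Y)$ be a fully faithful
exact functor. Then there is a proper closed subset $W\subset Y$ such that $\cO_y$
lies in the essential image of $\Phi$ for all $y\notin W$, and both orthogonals to
the image consist of complexes supported on $W$.
\end{theorem}

By Lemma \ref{closed} it is enough to find one point $y$ with $\cO_y\in\cA$. We
first construct a twisted endomorphism of the kernel and show that it has nonzero
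eigenvalues. We then use it to compare the two adjoints of $\Phi$. The hypothesis
on $K_X$ is needed only in the last step, Proposition \ref{good}. Put
$$
L=p^*\omega_X^{-1}\ot q^*\omega_Y .
$$

\begin{lemma}\label{phi}
The space $\Hom(E,E\ot L)$ is one-dimensional. If $\varphi$ is a generator, then
its restriction $\varphi_x$ to $\{x\}\times Y$ is nonzero for every $x\in X$.
\end{lemma}

\begin{proof}
By (\ref{adj}), the functor $\Phi^*\Phi$ is given by the convolution
$\mathcal K\in D^b(X\times X)$ of the kernels $E$ and $E^\vee\ot q^*\omega_Y[n]$.
This functor is isomorphic to the identity. The uniqueness statement of
\cite[Theorem 2.2]{O1} gives $\mathcal K\cong\Delta_*\cO_X$, where $\Delta$ is the
diagonal embedding. On the other hand, base change shows that
$\Delta^*\mathcal K\cong p_*(E\ot E^\vee\ot q^*\omega_Y)[n]$. Therefore
$$
p_*\cHom(E,E\ot L)\cong\Delta^*\Delta_*\cO_X\ot\omega_X^{-1}[-n].
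$$
The $i$-th cohomology sheaf of this complex is $\Omega_X^{n-i}\ot\omega_X^{-1}$. It
is zero for $i<0$ and equals $\cO_X$ for $i=0$. Thus
$\Hom(E,E\ot L)=H^0(X,\cO_X)$. All the cohomology sheaves are locally free, so
taking cohomology commutes with taking the derived fibre at $x$. Hence $\varphi_x$
is the value at $x$ of a nonzero constant function.
\end{proof}

Fix a generator $\varphi$ and let $S=S(E,\varphi)$ be its spectrum. It is finite
over $X\times Y$, hence projective. We write its points as triples
$(x,y,\lambda)$. Let $S^\times\subset S$ be the open subset where $\lambda\ne0$.

\begin{proposition}\label{dominant}
The image of $S^\times$ in $X$ contains a dense open subset.
\end{proposition}

\begin{proof}
The image is constructible. If the assertion fails, there is a nonempty affine
open $V\subset X$ such that over $V\times Y$ the spectrum lies in the zero section.
We may assume that $\omega_X$ is trivial on $V$. Take $x\in V$. Lemma \ref{trace}
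gives
$$
\tr\bigl(\varphi_x\circ\Phi(\varepsilon)\bigr)=0\qquad
\text{for all }\varepsilon\in\Ext^n(\cO_x,\cO_x).
$$
Since $\Phi$ is full, every element of $\Ext^n(E_x,E_x)$ has the form
$\Phi(\varepsilon)$. The pairing (\ref{serre}) is perfect, so $\varphi_x=0$. This
contradicts Lemma \ref{phi}.
\end{proof}

\para\label{nu}
The transpose of $\varphi$ is a morphism
$E^\vee\ot p^*\omega_X\to E^\vee\ot q^*\omega_Y$. By (\ref{adj}) it defines a
morphism of functors
$$
\nu:\Phi^!\longrightarrow\Phi^* .
$$
Fix $y\in Y$ and a basis of the fibre of $\omega_Y$ at $y$. Then $\varphi$ restricts
to $\varphi_y:E_y\to E_y\ot\omega_X^{-1}$, and
\begin{equation}\label{nuy}
\nu_{\cO_y}:\ \Phi^!(\cO_y)=E_y^\vee\ot\omega_X[n]\longrightarrow
E_y^\vee[n]=\Phi^*(\cO_y)
\end{equation}
is the shifted transpose of $\varphi_y$.

\begin{lemma}\label{summand}
Let $F\in D^b(Y)$ and $M\in D^b(X)$. Suppose that there are morphisms
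$i:M\to\Phi^!F$ and $r:\Phi^*F\to M$ with $r\circ\nu_F\circ i=\mathrm{id}_M$. Then
$\Phi(M)$ is a direct summand of $F$.
\end{lemma}

\begin{proof}
Let $u:M\to\Phi^!\Phi M$ be the unit and $c:\Phi^*\Phi M\to M$ the counit. By
adjunction there are $\alpha:\Phi M\to F$ and $\beta:F\to\Phi M$ with
$i=\Phi^!(\alpha)\circ u$ and $r=c\circ\Phi^*(\beta)$. As $\Phi$ is full, we have
$\beta\circ\alpha=\Phi(e)$ for an endomorphism $e$ of $M$. Put
$v=c\circ\nu_{\Phi M}\circ u$. The naturality of $\nu$, $c$ and $u$ gives
\begin{align*}
\mathrm{id}_M&=c\circ\Phi^*(\beta\alpha)\circ\nu_{\Phi M}\circ u=e\circ v,\\
\mathrm{id}_M&=c\circ\nu_{\Phi M}\circ\Phi^!(\beta\alpha)\circ u=v\circ e .
\end{align*}
So $e$ is invertible, and hence so is $\beta\circ\alpha$.
\end{proof}

\begin{proposition}\label{good}
Suppose that $K_X$ is pseudo-effective, with non-nef locus $N$. Let
$(x,y,\lambda)$ be a point of $S$ with $\lambda\ne0$ and $x\notin N$. Then
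$y\notin W$. Moreover, the fibre $S_y$ of $S$ over $y$ is connected and lies in
$S^\times$, and the pull-back of $K_X$ has degree zero on every curve in $S_y$.
\end{proposition}

\begin{proof}
The set $S_y$ is the spectrum of $\varphi_y$. It lies in the total space of
$\omega_X^{-1}$ and is finite over $X$. Call a point $(x',\lambda')\in S_y$
\emph{good} if $\lambda'\ne0$ and $x'\notin N$.

Let $\Gamma\subset S_y$ be an irreducible curve containing a good point. Let
$\widetilde\Gamma$ be its normalization, and $f:\widetilde\Gamma\to X$ the induced
finite morphism. The tautological section $\tau$ gives a nonzero section of
$f^*\omega_X^{-1}$. Therefore $\deg f^*K_X\le0$, with equality only if $\tau$ has no
zeros on $\Gamma$. But $f(\widetilde\Gamma)$ is not contained in $N$. By Lemma
\ref{curve} we have $\deg f^*K_X\ge0$, with equality only if $f(\widetilde\Gamma)$
misses $N$. So the degree is zero, and all points of $\Gamma$ are good.

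Any two points of a connected projective scheme are joined by a chain of
irreducible curves. Hence the connected component of $S_y$ through $(x,\lambda)$
consists of good points, and $K_X$ has degree zero on all its curves. In
particular, this component does not meet the zero section. Lemma \ref{split}(b)
gives a decomposition
$$
(E_y,\varphi_y)\cong(M_1,\varphi_1)\oplus(M_2,\varphi_2),
$$
in which $M_1\ne0$ and $\varphi_1$ is invertible.

In view of (\ref{nuy}), Lemma \ref{summand} applies to $F=\cO_y$ and
$M=M_1^\vee[n]$. The object $\Phi(M)$ is nonzero and $\cO_y$ is indecomposable, so
$\cO_y\cong\Phi(M)$. Thus $y\notin W$.

Finally, $\Phi^*$ is fully faithful on $\cA$, so $E_y^\vee[n]=\Phi^*(\cO_y)$ is
indecomposable. Hence $M_2=0$, and the component considered above is all of $S_y$.
\end{proof}

\para
\textbf{Proof of Theorem \ref{main}.}
The field $k$ is uncountable, so $N$ contains no dense open subset of $X$. By
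Proposition \ref{dominant} there is a point $(x,y,\lambda)\in S$ with
$\lambda\ne0$ and $x\notin N$. By Proposition \ref{good} we have $y\notin W$. The
theorem now follows from Lemma \ref{closed} and the equality
${}^\perp\cA=\cB\ot\omega_Y^{-1}$. \qed

\begin{corollary}
Suppose that one component of a semiorthogonal decomposition of $D^b(Y)$ is
equivalent to $D^b(X)$, where $X$ is smooth and projective, $\dim X=\dim Y$, and
$K_X$ is pseudo-effective. Then all the other components are supported on a proper
closed subset. In particular, none of them contains an object of nonzero rank, and
there is no second component of the same kind.
\end{corollary}

\begin{proof}
Each of the other components lies in one of the two orthogonals to $D^b(X)$. A
second component of the same kind would contain $\cO_y$ for general $y$.
\end{proof}

\begin{remark}
The pull-back to $Y=X\times\mathbb P^1$ shows that the equality of dimensions is
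needed in Theorem \ref{main}. Pseudo-effectivity is needed too, even if $X$ and $Y$
are birational. Let $\sigma:Y\to X=\mathbb P^2$ be the blow-up of the base points of
a general pencil of complex cubics. By \cite{Br} there is an autoequivalence $\Psi$
of $D^b(Y)$ which takes $\cO_y$, for general $y$, to a line bundle on an elliptic
fibre. Put $\Phi=\Psi^{-1}\circ\sigma^*$. If $R$ is an exceptional curve of
$\sigma$, then $B=\Psi^{-1}(\cO_R(-1))$ lies in $\cB$. The curve $R$ meets every
smooth fibre transversally in one point. Hence
$$
\Ext^\bullet(\cO_y,B)=\Ext^\bullet(\Psi(\cO_y),\cO_R(-1))\ne0
$$
for general $y$, and $W=Y$.
\end{remark}

\section{Derived categories of minimal models}

\para
We now ask where the set $W$ lies. Denote by
$R(X)=\bigoplus_{m\ge0}H^0(X,\omega_X^m)$ the canonical ring of $X$, and by
$\kappa(X)$ its Kodaira dimension. If $\kappa(X)\ge0$, then $K_X$ is
pseudo-effective, and the results of \S 2 apply.

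\begin{theorem}\label{ring}
Let $\Phi:D^b(X)\to D^b(Y)$ be a fully faithful exact functor, where $X$ and $Y$
are smooth projective varieties of the same dimension and $\kappa(X)\ge0$. Then
$\Phi$ induces an injective homomorphism of graded algebras
$$
R(X)\longrightarrow R(Y),\qquad\eta\longmapsto\eta' .
$$
For every $m>0$ and every $\eta\in H^0(X,\omega_X^m)$, the form $\eta'$ vanishes
on $W$.
\end{theorem}

\begin{proof}
1) \textsc{Construction.} By Theorem \ref{main} the open set $U=Y\setminus W$ is
nonempty. For $y\in U$ we have $\cO_y\in\cA$ and $\Phi^*(\cO_y)\cong E_y^\vee[n]$.
Therefore
\begin{equation}\label{ext}
\Ext^i(E_y,E_y)\cong\Ext^i(\cO_y,\cO_y)\qquad\text{for all $i$ and all $y\in U$.}
\end{equation}
So the derived fibres of the complex $q_*\cHom(E,E)$ have cohomology of constant
dimension on $U$. It follows that its cohomology sheaves are locally free on $U$
and commute with passage to fibres. They vanish in negative degrees, and in degree
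zero we get the sheaf $\cO_U$ generated by the identity. Consequently
$$
\Hom_{X\times U}(E,\,E\ot q^*\omega_Y^m)=H^0(U,\omega_Y^m).
$$
For $\eta\in H^0(X,\omega_X^m)$ consider the composition
$$
E\xrightarrow{\ \varphi^m\ }E\ot L^m\xrightarrow{\ \eta\ }E\ot q^*\omega_Y^m .
$$
Over $X\times U$ it is multiplication by a unique $\eta'\in H^0(U,\omega_Y^m)$.
Applying it to an eigenvector of $\varphi$, we find
\begin{equation}\label{eigen}
\lambda^m\,\eta(x)=\eta'(y)\qquad\text{for all }(x,y,\lambda)\in S\text{ with }y\in U.
\end{equation}
By (\ref{ext}) we have $E_y\ne0$ for $y\in U$, so $S$ has a point over every such
$y$. Thus (\ref{eigen}) determines $\eta'$. It also shows that $\eta\mapsto\eta'$ is
linear and multiplicative.

\smallskip
2) \textsc{Regularity.} Choose an irreducible component $Z$ of $S$ which dominates
$Y$, and give it the reduced structure. It is projective, so it maps onto $Y$. By
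(\ref{eigen}), the pull-back of $\eta'$ agrees with the regular section
$\tau^m\eta$ on a dense open subset of $Z$. Suppose that $\eta'$ has a pole along a
prime divisor, and let $y$ be a general point of this divisor. Then $1/\eta'$ is
regular near $y$ and vanishes at $y$. On the other hand,
$(1/\eta')\cdot\tau^m\eta=1$ in a neighbourhood of the nonempty fibre of $Z$ over
$y$. This is impossible. As $Y$ is smooth, $\eta'$ is regular on $Y$, and the
equality (\ref{eigen}) holds at all points of $Z$.

\smallskip
3) \textsc{Injectivity.} Let $\eta\ne0$ and $m>0$. By Proposition \ref{dominant}
there is a point $(x,y,\lambda)\in S$ with $\lambda\ne0$ and $\eta(x)\ne0$. Then
$x\notin N$, so $y\in U$ by Proposition \ref{good}. Now (\ref{eigen}) gives
$\eta'(y)\ne0$.

\smallskip
4) \textsc{Vanishing on $W$.} Let $m>0$, and let $y\in Y$ be any point with
$\eta'(y)\ne0$. Choose a point $(x,y,\lambda)\in Z$ over it. By step 2 we have
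$\lambda^m\eta(x)\ne0$. Hence $\lambda\ne0$ and $x\notin N$, and Proposition
\ref{good} gives $y\notin W$.
\end{proof}

\begin{theorem}\label{minimal}
Let $X$ and $Y$ be birational smooth projective varieties with $\kappa(Y)\ge0$, and
let $\Phi:D^b(X)\to D^b(Y)$ be any fully faithful exact functor. Then the
orthogonals to the image of $\Phi$ are supported on the stable base locus of $K_Y$.
In particular, if $K_Y$ is semiample, then $\Phi$ is an equivalence.

The same holds if $X$ and $Y$ are only assumed to have the same dimension and the
same plurigenera.
\end{theorem}

\begin{proof}
Birational smooth projective varieties have the same plurigenera. So in both cases
$\kappa(X)\ge0$, and the injection of Theorem \ref{ring} is bijective in every
degree. Hence all pluricanonical forms of positive degree on $Y$ vanish on $W$,
that is, $W\subset\mathbf B(K_Y)$. It remains to apply Lemma \ref{closed}.
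\end{proof}

\begin{remark}
No relation between $\Phi$ and a birational map is assumed here, and the support of
the kernel may be all of $X\times Y$. The bound on $W$ is attained. Indeed, if $K_X$
is semiample and $\Phi$ is the pull-back to the blow-up $Y$ of a smooth centre of
codimension at least two, then both $W$ and $\mathbf B(K_Y)$ are equal to the
exceptional divisor.

The abundance conjecture asserts that a nef canonical class is semiample. A proof
in characteristic zero is given in the recent preprint \cite{Ab}. Granting it,
Theorem \ref{minimal} applies to every smooth complex minimal model. We do not use
\cite{Ab} anywhere else.
\end{remark}

\para
In general $X$ and $Y$ need not be birational, as the derived equivalent K3 surfaces
of \cite{O1} show. The only obstruction comes from curves on which $K_X$ is
numerically trivial. Following \cite{K2}, we write $X\le_KY$ if there are birational
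morphisms $f:Z\to X$ and $g:Z\to Y$ from a smooth projective variety such that
$g^*K_Y-f^*K_X$ is linearly equivalent to an effective divisor. For equivalences
between varieties of general type, the next theorem goes back to Kawamata \cite{K1}.

\begin{theorem}\label{birational}
Let $X$ and $Y$ be smooth complex projective varieties of the same dimension.
Suppose that $X$ is not uniruled, and that $K_X\cdot\Gamma\ne0$ for every irreducible
curve $\Gamma$ through a very general point of $X$. If there is a fully faithful
exact functor $\Phi:D^b(X)\to D^b(Y)$, then $X$ and $Y$ are birational and
$X\le_KY$. If in addition $K_Y$ is semiample, then $\Phi$ is an equivalence.
\end{theorem}

\begin{proof}
The class $K_X$ is pseudo-effective by \cite{BDPP}. Let $U'$ be the set of points
$y\notin W$ such that $S_y$ is finite and lies in $S^\times$. It is open, because $S$
is proper over $Y$. By Proposition \ref{dominant} there is a point
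$(x,y,\lambda)\in S^\times$ with $x$ very general. By Proposition \ref{good} we have
$y\notin W$, the set $S_y$ is connected, and $K_X$ has degree zero on its curves. The
hypothesis on $X$ forces $S_y$ to be a single point. Hence $U'$ is nonempty.

For $y\in U'$ the complex $E_y$ has finite support. By (\ref{ext}) it has only scalar
endomorphisms and no negative self-extensions. Such a complex is a shift of the
structure sheaf of a point \cite[Lemma 4.5]{Hu}. So $S_y$ is a single point. Different
points of $U'$ give different points of $X$, since $\Phi^*$ is fully faithful on $\cA$.

Thus the part of $S$ lying over $U'$ maps properly and bijectively to $U'$, and
injectively to $X$. Its closure is irreducible and, in characteristic zero,
birational to both $X$ and $Y$. Let $Z$ be a resolution of this closure, with its
morphisms $f$ and $g$ to $X$ and $Y$. Then $\tau$ is a nonzero section of
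$g^*\omega_Y\ot f^*\omega_X^{-1}$, so $X\le_KY$. The last assertion follows from
Theorem \ref{minimal}.
\end{proof}

\section*{Appendix}

Traces need not be additive for morphisms of distinguished triangles. They are
additive for morphisms of filtered complexes, which is the case used in Lemma
\ref{trace}. This is well known (see \cite[Chapter V]{Il}), and we recall the proof.

\begin{lemmaA}
Let $Y$ be a smooth projective variety. Let $F$ be a bounded complex of
quasi-coherent sheaves on $Y$, with a finite filtration by subcomplexes whose graded
pieces have coherent cohomology. Let $u:F\to F\ot\omega_Y[n]$ be a morphism of
complexes which preserves the filtration. Then $\tr u$ is the sum of the traces of
the morphisms induced on the graded pieces.
\end{lemmaA}

\begin{proof}
By induction we may assume that the filtration consists of one subcomplex
$F'\subset F$. Any bounded complex of quasi-coherent sheaves on $Y$ with coherent
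cohomology receives a quasi-isomorphism from a bounded complex of vector bundles.
Choose one, $V'\to F'$, and then a second one from a complex $V''$ to the cone of
$V'\to F$. These data define a complex $V$ with terms $V^i=V'^i\oplus V''^i$, which
contains $V'$ as a subcomplex with quotient $V''$. They also define a
quasi-isomorphism $V\to F$ extending $V'\to F'$.

For a complex $G$ with a subcomplex $G'$, let $\cH(G)\subset\cHom^\bullet(V,G)$ be the
subcomplex of maps which take $V'$ into $G'$. There is an exact sequence
$$
0\to\cHom^\bullet(V'',G)\to\cH(G)\to\cHom^\bullet(V',G')\to0 .
$$
Therefore $\cH(V)\to\cH(F)$ is a quasi-isomorphism, and $u$ defines a class in
$\mathbb H^n(Y,\cH(V)\ot\omega_Y)$. The natural maps from $\cH(V)$ to the endomorphism
complexes of $V$, $V'$ and $V''$ take this class to the classes of $u$ and of the
morphisms induced on $F'$ and $F/F'$. Local sections of $\cH(V)$ are block triangular
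matrices, so the supertrace $\cH(V)\to\cO_Y$ is the sum of the supertraces of the two
diagonal blocks. Passing to hypercohomology proves the lemma.
\end{proof}

\end{document}
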